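# A dimension-free Kirszbraun theorem for multiple-valued maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Lipschitz $Q$-valued map from a subset of a Hilbert space into a Hilbert space extends to the whole space, with a loss in the Lipschitz constant that depends only on $Q$. The optimal loss is $\Theta(Q)$ for the bottleneck and Hausdorff metrics, and $Q^{1+o(1)}$ for Almgren's quadratic metric.

## 1. Introduction

For a Banach space $Y$, let $\mathcal A_Q(Y)$ be the space of unordered $Q$-tuples $T=\sum_{i=1}^Q\delta_{y_i}$ in $Y$. For $1\le r\le\infty$ it carries the metric
$$\mathcal G_r\Big(\sum\delta_{x_i},\sum\delta_{y_i}\Big)=\min_{\pi\in S_Q}\big\|(|x_i-y_{\pi(i)}|)_i\big\|_{\ell_r}.$$
Here $\mathcal G_2$ is Almgren's metric and $\mathcal G_\infty$ is the bottleneck metric. Let $Y(Q)$ be the space of nonempty subsets of $Y$ with at most $Q$ points, with the Hausdorff metric.

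Let $\kappa_r(Q)\in[1,\infty]$ be the least constant with the following property. For all Hilbert spaces $H,Y$ and every nonempty $A\subset H$, each $1$-Lipschitz map $f:A\to(\mathcal A_Q(Y),\mathcal G_r)$ has a $\kappa_r(Q)$-Lipschitz extension to $H$. Define $\kappa_{\rm set}(Q)$ in the same way for the target $Y(Q)$.

Kirszbraun's theorem [Ki] says that these constants equal $1$ when $Q=1$. The multiple-valued Kirszbraun problem asks whether they are finite for $Q\ge2$. Questions about dimension-free extension of $Q$-valued maps go back to Bouafia, De Pauw and Goblet [BDG, §2.4].

### Previous results

Write $m=\dim H$ and $n=\dim Y$.

* Almgren [Al] proved an extension theorem for finite $m,n$. Goblet [Go], De Lellis–Spadaro [DS, Theorem 1.7] and [BDG, Theorem 2.4.3] give constants $C(m,Q)$.
* Logaritsch and Marchese [LM] showed that $\kappa_2(2)\ge\sqrt{3/2}$, so some loss is necessary.
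* Kovalev [K1] recently proved that if $Y$ is an absolute $\lambda$-Lipschitz retract, then $(\mathcal A_Q(Y),\mathcal G_\infty)$ and $Y(Q)$ are absolute Lipschitz retracts, with constants $(3Q-2)\lambda$ and $(6Q-5)\lambda$. For $Y=\mathbb R^n$ this gives extension constants $O(Q\sqrt n)$ for these two metrics and $O(Q^{3/2}\sqrt n)$ for $\mathcal G_2$. It does not apply to $\ell_2$, which is not an absolute Lipschitz retract.

Each of these upper bounds depends on $m$ or $n$. To my knowledge, finiteness of $\kappa_r(Q)$ was not known for any $Q\ge2$.

### New results

**Theorem 1.** Let $Q\ge 2$.

**(a)** There is a universal constant $C$ such that
$$Q/5\le\kappa_\infty(Q)\le CQ,\qquad Q/5\le\kappa_{\rm set}(Q)\le CQ.$$
The upper bounds also hold, with $C=C(H,Y)$, when $H$ is a $2$-uniformly smooth Banach space and $Y$ is a $2$-uniformly convex Banach space.

**(b)** For every $\varepsilon>0$ and $2\le r\le\infty$,
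$$Q/5\le\kappa_r(Q)\le C_\varepsilon Q^{1+\varepsilon}.$$
More precisely, for Hilbert spaces $H,Y$, every map $A\to\mathcal A_Q(Y)$ that is $1$-Lipschitz for $\mathcal G_2$ has an extension that is $C_\varepsilon Q^{1/2+\varepsilon}$-Lipschitz for $\mathcal G_\infty$.

The last statement implies the upper bound on $\kappa_r$, because $\mathcal G_2\le Q^{1/2-1/r}\mathcal G_r$ and $\mathcal G_r\le Q^{1/r}\mathcal G_\infty$. Part (a) alone gives only $\kappa_2(Q)=O(Q^{3/2})$. I do not know whether the $\varepsilon$ in (b) can be removed.

The authors of [BDG, §1] note the lack of a replacement for Almgren's embedding when $Y=\ell_2$. Theorem 1 gives Almgren's embedding–retraction pair in every dimension.

**Corollary 2.** For every Hilbert space $Y$ there are a Hilbert space $E$ and maps $\xi:(\mathcal A_Q(Y),\mathcal G_2)\to E$ and $\rho:E\to(\mathcal A_Q(Y),\mathcal G_2)$ such that $\rho\circ\xi=\mathrm{id}$, $\operatorname{Lip}\xi\le1$ and $\operatorname{Lip}\rho\le C_\varepsilon Q^{3+\varepsilon}$.

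The new part is $\rho$. Sorted projections, which go back to Almgren, are already known to have dimension-free distortion [D].

*Proof.* Let $G:Y\to L_2(\Omega)$ be an isonormal Gaussian process. Let $\xi(\sum\delta_{y_i})\in L_2(\Omega;\mathbb R^Q)$ be the increasing rearrangement of $(G(y_i))_i$. Sorting gives optimal matchings on the line, so $\xi$ is $1$-Lipschitz. Given two tuples, with probability at least $1/2$ we have $|G(x_i-y_j)|\ge|x_i-y_j|/(2Q^2)$ for all $i,j$. Hence $\operatorname{Lip}\xi^{-1}\le2\sqrt2\,Q^2$. Extend $\xi^{-1}$ by Theorem 1(b). ∎

### Method

In Akofor's approach to retractions between finite subset spaces [Ak], nearby configurations split into corresponding clusters, on which single-valued constructions can be used. Their points are tracked by *proximal complete relations*. The retraction problem of [Ak] has since been solved by Kovalev [K2].

Here we assemble optimal matchings (or, for the Hausdorff metric, such relations) into a graph lying over the domain, like the Riemann surface of a multiple-valued function. The map is single-valued on this graph. We give the graph a metric of Markov type $2$ and apply Ball's extension theorem (§3).

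It then remains to bound how far a tracked point can travel. For (a), it cannot leave its cluster (§4). For (b), we need a finer choice of configurations and clusters (§5). The lower bounds come from a Chern class (§6).

## 2. Preliminaries

For a finite sequence in a normed space and $2<q\le\infty$, put
$$V_q(b_0,\dots,b_t)=\max_{k_0<\dots<k_l}\big\|(|b_{k_i}-b_{k_{i-1}}|)_i\big\|_{\ell_q}.$$
This is a seminorm on sequences. It is invariant under reversal, subadditive under concatenation of paths, and does not increase on passing to a subsequence. Note that $V_\infty$ is the diameter.

A metric space has *Markov type 2 with constant $\mu$* if
$$\mathbb E\,d(X_t,X_0)^2\le\mu^2t\,\mathbb E\,d(X_1,X_0)^2$$
whenever $(X_t)$ is the image in that space of a stationary reversible Markov chain on a finite set.

Besides Kirszbraun's theorem, we use two published results.

**Ball's theorem** ([Ba]; see also [NPSS]). If $Z$ has Markov type 2 with constant $\mu$ and $Y$ is $2$-uniformly convex, then every $L$-Lipschitz map from a subset of $Z$ to $Y$ has a $C_Y\mu L$-Lipschitz extension to $Z$. For Hilbert spaces, $C_Y$ is universal.

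**Lépingle's inequality** [Le]. For $2<q\le\infty$, every real square-integrable martingale satisfies
$$\mathbb E\,V_q(M_0,\dots,M_t)^2\le C_q\sum_{k=1}^t\mathbb E|M_k-M_{k-1}|^2.\tag{1}$$

The same inequality holds in Hilbert space, since Minkowski's inequality gives $V_q(M)^2\le\sum_jV_q(M^j)^2$ in orthonormal coordinates. For $q=\infty$ it holds in every $2$-uniformly smooth space, with a constant depending on the space, by Doob's inequality and Pisier's martingale inequality [Pi].

**Reduction to finite sets.** It suffices to prove the upper bounds with $H$ replaced by an arbitrary finite subset $M\subset H$ that meets $A$, and $A$ replaced by $A\cap M$.

To see this, represent configurations by elements of $Y^Q$. Each of our distances is a minimum of finitely many continuous convex functions on $Y^Q\times Y^Q$, so it is weakly lower semicontinuous. Fix $a_0\in A$, and let $L$ be the desired Lipschitz constant. For $p\in A$, let $E_p$ be the finite set of representatives of $f(p)$. For $p\notin A$, let $E_p$ consist of the representatives of all configurations within $L|p-a_0|$ of $f(a_0)$.

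Since $Y$ is reflexive, $\prod_pE_p$ is compact in the product of the weak topologies. The Lipschitz constraints are closed, and the finite case gives them the finite intersection property. So they can all be satisfied at once.

In §§4–5 we therefore assume that $A\subset M$ and that $M$ is finite.

## 3. Extension on a graph over the domain

**Proposition 3.** Let $H,Y$ be Hilbert spaces and $2<q\le\infty$. Let $Z$ be the vertex set of a finite graph, let $Z_0\subset Z$, and let $b:Z\to H$ and $y:Z_0\to Y$ be maps. Suppose every walk $z_0,\dots,z_k$ with both ends in $Z_0$ satisfies
$$|y(z_0)-y(z_k)|\le\Lambda\, V_q(b(z_0),\dots,b(z_k)).\tag{2}$$
Then $y$ has an extension $\tilde y:Z\to Y$ such that
$$|\tilde y(z)-\tilde y(z')|\le C_q\Lambda\,|b(z)-b(z')|\quad\text{for all adjacent }z,z'.$$
For $q=\infty$ the same holds for $2$-uniformly smooth $H$ and $2$-uniformly convex $Y$, with a constant depending on these spaces.

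*Proof.* We may assume that the graph is connected. Let $D(z,z')$ be the minimum of $V_q(b(\omega))$ over walks $\omega$ from $z$ to $z'$. The minimum is attained, since loops can be erased. This is a pseudometric, and $D(z,z')=|b(z)-b(z')|$ for adjacent vertices. (For $q=\infty$, compare the Lipschitz light maps of [CK].)

By (2), $y$ is $\Lambda$-Lipschitz for $D$. By Ball's theorem, applied to the metric quotient, it suffices to bound the Markov type 2 constant of $D$ in terms of $q$.

Let $(X_k)$ be the image in $Z$ of a stationary reversible chain, and put $b_k=b(X_k)$. We first show that
$$\mathbb E\,V_q(b_0,\dots,b_t)^2\le C_q\,t\,\mathbb E|b_1-b_0|^2.\tag{3}$$
We use the Lyons–Zheng forward–backward decomposition, as in [NPSS]. Let $\beta_j$ be the conditional expectation of $b_{j+1}-b_j$ given the state at time $j$. By reversibility, it is also the conditional expectation of $b_{j-1}-b_j$. Thus
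$$d_j=b_{j+1}-b_j-\beta_j,\qquad d_j'=b_{j-1}-b_j-\beta_j$$
are martingale differences in forward and in backward time, respectively. Their $L_2$ norms are at most $2\|b_1-b_0\|_{L_2}$. Telescoping gives
$$2b_k=b_0+b_1+\sum_{j=1}^kd_j-\sum_{j=1}^kd_j'-(b_{k+1}-b_k).$$
Apply (1) to the first sum, and to the second after reversing time. The last sequence has $q$-variation at most $2(\sum_{k\le t}|b_{k+1}-b_k|^2)^{1/2}$. This proves (3).

Now join $X_{k-1}$ to $X_k$ by a walk realizing $v_k=D(X_{k-1},X_k)$, and concatenate these pieces. Consider the increments along any subsequence of the resulting walk.

Increments within single pieces have total $\ell_q$ norm at most $(\sum v_k^q)^{1/q}$. An increment from piece $k$ to piece $k'>k$ is at most $v_k+|b_k-b_{k'-1}|+v_{k'}$. Each piece occurs at most once as such a $k$, and at most once as such a $k'$. Hence
$$D(X_0,X_t)\le V_q(b_0,\dots,b_t)+3\Big(\sum_{k=1}^tv_k^2\Big)^{1/2}.$$
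Square, take expectations, and use (3) together with $|b_1-b_0|\le D(X_0,X_1)$. ∎

## 4. The upper bounds in Theorem 1(a)

Let $f$ be $1$-Lipschitz for $\mathcal G_\infty$ or for the Hausdorff metric. For $p\in M$ choose a nearest point $a(p)\in A$. List the points of $f(a(p))$ as $y(p,1),\dots,y(p,Q)$, repeating points if necessary in the Hausdorff case.

Put $Z=M\times[Q]$, $Z_0=A\times[Q]$ and $b(p,i)=p$. For each unordered pair $p\ne p'$, join the two fibers as follows.

* For $\mathcal G_\infty$, use one optimal matching.
* For the Hausdorff metric, join $(p,i)$ to $(p',j)$ whenever $|y(p,i)-y(p',j)|$ is at most the Hausdorff distance of the two sets. This is a proximal complete relation in the sense of [Ak]: each vertex of either fiber has a neighbor in the other.

Consider a walk $z_0,\dots,z_k$ over points $p_0=a\in A,p_1,\dots,p_k$ that form a set of diameter $\delta$. Then $|p_l-a(p_l)|\le\delta$. Consequently $|y(z_l)-y(z_{l+1})|\le3\delta$, and each $y(z_l)$ is within $2\delta$ of some point $w_l$ of $f(a)$. Take $w_0=y(z_0)$.

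Consecutive points $w_l$ are within $7\delta$ of each other, and they take at most $Q$ values. Erasing loops gives
$$|y(z_k)-y(z_0)|\le7(Q-1)\delta+2\delta\le7Q\delta.$$

So Proposition 3 applies with $q=\infty$ and $\Lambda=7Q$. Let $F(p)$ be the configuration $\tilde y(p,1),\dots,\tilde y(p,Q)$. Then $F$ extends $f$, and the edges between any two fibers show that $F$ is $CQ$-Lipschitz. ∎

## 5. The upper bound in Theorem 1(b)

Let $f:A\to\mathcal A_Q(Y)$ be $1$-Lipschitz for $\mathcal G_2$. Since $A$ is finite, we may take $Y=\mathbb R^n$. Fix $\alpha\in[1/2,1)$ and $q\in(2,\infty)$. In this section, constants $C,C_0,C_1$ depend only on $\alpha$ and $q$. Balls are closed, and $\wedge$ denotes the pointwise minimum.

We will choose a configuration $g(p)$ over each $p\in M$ so that (2) holds with $\Lambda$ close to $\sqrt Q$.

### 5.1. A multiscale norm

The variable $s$ ranges over the dyadic numbers $2^k$, $k\in\mathbb Z$. Let $\mathcal L$ be the $L_1$ space of families $u=(u_s)$ of functions on $\mathbb R^n$, with norm
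$$\|u\|=\sum_ss^\alpha\|u_s\|_1.$$
Let $\gamma_s^x$ be the density of $N(x,s^2I)$, and write $\gamma^x=(\gamma^x_s)_s$. For $\sigma=\sum c_i\delta_{x_i}$ put $\widehat\sigma=\sum c_i\gamma^{x_i}$.

If $d=|x-y|$, then $\int\sqrt{\gamma_s^x\gamma_s^y}=\exp(-d^2/8s^2)$. Hence
$$\big\|\sqrt{\gamma_s^x}-\sqrt{\gamma_s^y}\big\|_2\le\frac d{2s},\qquad\|\gamma_s^x-\gamma_s^y\|_1\le2\wedge\frac ds,\qquad\|\gamma_s^x\wedge\gamma_s^y\|_1\le\exp\Big(-\frac{d^2}{8s^2}\Big).\tag{4}$$

For two tuples of equal size, put $W(T,T')=\min_\pi\sum_i|x_i-y_{\pi(i)}|^\alpha$. Multiscale $L_1$ approximations of transport costs are familiar [IT, LC]. We need a dimension-free version.

**Lemma 4.** There is $K$ with $1\le K\le C\sqrt{\log 2Q}$ such that, for $k\le Q$ and $T,T'\in\mathcal A_k(\mathbb R^n)$,
$$K^{-1}W(T,T')\le\|\widehat T-\widehat{T'}\|\le C_0W(T,T').$$

*Proof.* The upper bound follows from $\sum_ss^\alpha(2\wedge d/s)\le C_0d^\alpha$.

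For the lower bound, let $w=W(T,T')>0$, let $\sigma=T-T'$, and let $S$ be the union of the supports of $T$ and $T'$. The optimal matching cost for the metric $|x-y|^\alpha\wedge w$ is still $w$. By Kantorovich duality there is $\varphi:S\to[-w/2,w/2]$ with
$$|\varphi(x)-\varphi(y)|\le|x-y|^\alpha,\qquad\int\varphi\,d\sigma=w.$$
Let $\psi$ be $\varphi$ composed with a Borel nearest-point map $\mathbb R^n\to S$.

Fix $x\in S$. For a standard Gaussian vector $G$, put
$$\Gamma(G)=\max_{y\in S\setminus\{x\}}\frac{|\langle G,y-x\rangle|}{|y-x|}.$$
If $y\in S$ is nearest to $x+sG$, then $|x-y|^2\le2s\langle G,y-x\rangle$. Thus
$$|\psi(x+sG)-\varphi(x)|\le(2s\Gamma(G))^\alpha.\tag{5}$$
In particular, $a_s:=\int\psi\,\widehat\sigma_s$ tends to $w$ as $s\to0$.

Let $G'$ be an independent copy of $G$, and put $\chi_s(z)=\mathbb E\psi(z+\sqrt3\,sG')-\psi(z)$. Then $a_{2s}-a_s=\int\chi_s\widehat\sigma_s$. The vector $G''=(G+\sqrt3G')/2$ is standard Gaussian. Using (5) at scales $s$ and $2s$, and $\lambda^\alpha\le1+\lambda$, we get
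$$|\chi_s(x+sG)|\le s^\alpha\,\mathbb E\big[2+2\Gamma(G)+4\Gamma(G'')\mid G\big].$$

For $t\ge1$, a union bound gives $\mathbb E(\Gamma-t)_+\le4Q\exp(-t^2/2)$. Take $t=\sqrt{2\log(480Q^2)}$ and $\tau=2+6t$. Then
$$\int(|\chi_s|-\tau s^\alpha)_+\,\gamma_s^x\le24Q\exp(-t^2/2)\,s^\alpha=\frac{s^\alpha}{20Q}.$$
Summing over the at most $2Q$ atoms of $T$ and $T'$, counted with multiplicity, gives
$$|a_{2s}-a_s|\le\tau s^\alpha\|\widehat\sigma_s\|_1+s^\alpha/10.$$

Choose a dyadic $s_1$ with $w\le s_1^\alpha<2w$. Then $|a_{s_1}|\le s_1^\alpha\|\widehat\sigma_{s_1}\|_1$ and $\sum_{s<s_1}s^\alpha\le5w$. Telescoping over $s<s_1$ yields $w\le\tau\|\widehat\sigma\|+w/2$. Take $K=2\tau$. ∎

### 5.2. Best approximations move points only near the error

Let $C_1=\max\{16,\,2/(1-2^{\alpha-1})\}$. Choose an integer $N\ge1$ and numbers $0<\eta\le\theta\le1/(4N)$ such that
$$\max\Big\{\frac{C_0}N,\quad C_1\Big(\frac\eta\theta\Big)^{1-\alpha},\quad C_1Q^3\Big(\frac\theta\eta\Big)^\alpha\exp\Big(-\frac1{32N^2\theta^2}\Big)\Big\}\le\frac1{12K}.\tag{6}$$
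Choosing first $N$, then the ratio $\theta/\eta$, and then $\theta$, we can arrange that
$$\eta^{-1}\le C(\log2Q)^C.\tag{7}$$

**Lemma 5.** Let $\sum_{i\le Q}\delta_{x_i}$ and $\sum_{i\le Q}\delta_{y_i}$ be labeled so that $x_i\leftrightarrow y_i$ is optimal for $W$. For $I\subset[Q]$ put $u_I=\sum_{i\in I}(\gamma^{y_i}-\gamma^{x_i})$. Suppose $e\in\mathcal L$ satisfies
$$\|u_{[Q]}-e\|\le\|u_I-e\|\quad\text{for all }I\subset[Q].\tag{8}$$
If $x_j\ne y_j$, then there are $R>0$ and a set $I\ni j$ such that $x_i,y_i\in B(x_j,2R)$ for all $i\in I$, and
$$\big\|v\wedge|e|\big\|\ge\frac{(\eta R)^\alpha}{4K},\qquad\text{where } v_s=\mathbf 1_{s\le\theta R}\sum_{i\in I}(\gamma_s^{x_i}+\gamma_s^{y_i}).\tag{9}$$

*Proof.* Let $I(t)$ be the set of $i$ for which $x_i$ or $y_i$ lies in $B(x_j,t)$. Put $w(t)=\sum_{i\in I(t)}|x_i-y_i|^\alpha$. This function is nondecreasing, bounded, and at least $|x_j-y_j|^\alpha$. So there is a largest dyadic $R$ with $w(R)>(\eta R)^\alpha$. For this $R$,
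$$w(2R)\le(2\eta R)^\alpha\le2w(R).$$
In particular, $|x_i-y_i|\le2\eta R\le R/(2N)$ for $i\in I(2R)$.

By the pigeonhole principle there is $t\in[R,2R-R/N]$ with $w(t+R/N)-w(t)\le w(R)/N$. Put
$$I=I(t),\qquad J=I(t+R/N)\setminus I,\qquad O=[Q]\setminus(I\cup J),\qquad w=w(t).$$
Then $w>(\eta R)^\alpha$. The points with indices in $I$ lie in $B(x_j,2R)$. They are at distance at least $R/(2N)$ from the points with indices in $O$.

By (4) and Lemma 4,
$$\begin{aligned}
\|u_J\|&\le C_0w/N,\\
\|\mathbf 1_{s>\theta R}\,u_I\|&\le\sum_{s>\theta R}s^{\alpha-1}(2\eta R)^{1-\alpha}w\le C_1(\eta/\theta)^{1-\alpha}w,\\
\big\|v\wedge|u_O|\big\|&\le16Q^2(\theta R)^\alpha\exp\big(-1/(32N^2\theta^2)\big).
\end{aligned}$$
By (6), each of these is at most $w/(12K)$.

Put $z=u_J+u_O-e$. By (8), $\|u_I+z\|\le\|z\|$. Real numbers satisfy $|a+b|-|b|\ge|a|-2(|a|\wedge|b|)$. Integrating this gives $\|u_I\|\le2\big\||u_I|\wedge|z|\big\|$.

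The matching restricted to $I$ is still optimal, so Lemma 4 gives $\|u_I\|\ge w/K$. Finally,
$$|u_I|\wedge|z|\le\mathbf 1_{s>\theta R}|u_I|+|u_J|+v\wedge|u_O|+v\wedge|e|.$$
Thus $w/(2K)\le w/(4K)+\|v\wedge|e|\|$, which proves (9). ∎

### 5.3. The choice of configurations

For $a\in A$ put $h_s(a)=\big(\widehat{f(a)}_s\big)^{1/2}\in L_2(\mathbb R^n)$. Its norm is $\sqrt Q$. By (4) and the pointwise triangle inequality in $\ell_2^Q$,
$$\|h_s(a)-h_s(a')\|_2\le\frac{\mathcal G_2(f(a),f(a'))}{2s}\le\frac{|a-a'|}{2s}.$$
Extend $h_s$ to $M$ by Kirszbraun's theorem, and then project onto the ball of radius $\sqrt Q$. The extension is still $1/(2s)$-Lipschitz.

Put $m_s(p)=h_s(p)^2$ and $m(p)=(m_s(p))_s$. By Cauchy–Schwarz,
$$\|m_s(p)-m_s(p')\|_1\le2Q\wedge\frac{\sqrt Q\,|p-p'|}s.\tag{10}$$
Since $m(a)=\widehat{f(a)}$ on $A$, it follows that $\widehat T-m(p)\in\mathcal L$ for every $T\in\mathcal A_Q(\mathbb R^n)$.

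Let $g(p)$ minimize $\|\widehat T-m(p)\|$ over the finitely many $T\in\mathcal A_Q(\mathbb R^n)$ supported in $\bigcup_{a\in A}\operatorname{supp}f(a)$. On $A$ we take $g=f$.

**Lemma 6.** Let $p_0,\dots,p_k\in M$ with $p_0\in A$, and put $\delta=V_q(p_0,\dots,p_k)$. There is a finite union $U$ of balls and points, with total diameter at most $\Lambda_0\delta$, where
$$\Lambda_0=C(\log2Q)^C\,Q^{1/\alpha+q/2-3/2},$$
such that all the $g(p_l)$ are supported in $U$ and give the same mass to each component of $U$.

*Proof.* Assume $\delta>0$. Write $a=p_0$, $P=\{p_0,\dots,p_k\}$, $f(a)=\sum\delta_{x_i}$ and $e(p)=m(p)-m(a)$.

*Step 1: a common bound for the errors.* We use Rademacher–Menshov chaining. Let $P_j\ni a$ be a maximal subset of $P$ with mutual distances greater than $2^{-j}\delta$. Then $P_0=\{a\}$, and the definition of $V_q$ gives $|P_j|\le1+2^{jq}$. For $j\ge1$, assign to each point of $P_j$ a parent in $P_{j-1}$ within distance $2^{1-j}\delta$.

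Let $j_0=\lceil\log_2Q\rceil$, and consider the pointwise maximum $\Theta_s=\max_{p\in P_{j_0}}|h_s(p)-h_s(a)|$. At each level, bound the largest child–parent difference by the square root of the sum of the squares. This gives
$$\|\Theta_s\|_2\le\sum_{j=1}^{j_0}|P_j|^{1/2}\,\frac{2^{1-j}\delta}{2s}\le\frac\Delta s,\qquad\Delta:=CQ^{q/2-1}\delta\ge\delta.$$

Put $E_s=2h_s(a)\Theta_s+\Theta_s^2$ and $s_0=\Delta/\sqrt Q$. Every $p\in P$ is within $\delta/Q$ of $P_{j_0}$. By (10), for $s\ge s_0$ we therefore have
$$\|E_s\|_1\le\frac{3\sqrt Q\,\Delta}s,\qquad\big\|(|e_s(p)|-E_s)_+\big\|_1\le\frac\delta{\sqrt Q\,s}\quad(p\in P).\tag{11}$$

*Step 2: selection of balls.* For $p\in P$, label $g(p)=\sum\delta_{y_i(p)}$ so that $x_i\leftrightarrow y_i(p)$ is optimal for $W$. Replacing any of the $y_i(p)$ by the corresponding $x_i$ gives a competitor in the definition of $g(p)$. So (8) holds with $e=e(p)$.

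Apply Lemma 5 to every pair $(p,j)$ with $y_j(p)\ne x_j$. From the resulting balls $B(x_j,3R)$, select a disjoint subfamily greedily, in order of decreasing radius. Denote the selected balls by $B(c_\beta,3R_\beta)$, and their associated data by $p^\beta,I_\beta,v^\beta$. Each original ball lies in some $B(c_\beta,9R_\beta)$. Put
$$U=\operatorname{supp}f(a)\cup\bigcup_\beta B(c_\beta,9R_\beta).$$
For all $p$ and $j$, the points $x_j$ and $y_j(p)$ lie in the same component of $U$. This proves the assertions about supports and masses. It remains to bound $\sum R_\beta$.

*Step 3: the sum of the radii.* The sets $I_\beta$ are nonempty and disjoint, because $x_i\in B(c_\beta,2R_\beta)$ for $i\in I_\beta$. So there are at most $Q$ of them.

For $\beta\ne\beta'$, the centers of the Gaussians in $v^\beta$ are at distance at least $R_\beta$ from those in $v^{\beta'}$. By (4) and (6),
$$\sum_{\beta'\ne\beta}\|v^\beta\wedge v^{\beta'}\|\le16Q^3(\theta R_\beta)^\alpha\exp\Big(-\frac1{8\theta^2}\Big)\le\frac{(\eta R_\beta)^\alpha}{12K}.\tag{12}$$

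Let $t_s=\sum_\beta\big\|v_s^\beta\wedge|e_s(p^\beta)|\big\|_1$. Since the $I_\beta$ are disjoint, $t_s\le2Q$ for every $s$.

Nonnegative numbers satisfy
$$\sum_\beta(v^\beta\wedge E)\le E+\sum_{\beta\ne\beta'}(v^\beta\wedge v^{\beta'}),$$
as one sees by singling out the largest $v^\beta$. Together with (11), this gives, for $s\ge s_0$,
$$t_s\le\frac{4\sqrt Q\,\Delta}s+\sum_{\beta\ne\beta'}\|v_s^\beta\wedge v_s^{\beta'}\|_1.$$

By (9), $\sum_ss^\alpha t_s\ge\sum_\beta(\eta R_\beta)^\alpha/(4K)$. Absorb the overlap terms using (12), and note that $\sqrt Q\,\Delta=Qs_0$. We obtain
$$\sum_\beta\frac{(\eta R_\beta)^\alpha}{6K}\le2Q\sum_{s<s_0}s^\alpha+4Qs_0\sum_{s\ge s_0}s^{\alpha-1}\le CQs_0^\alpha.$$
Hence
$$\sum R_\beta\le\Big(\sum R_\beta^\alpha\Big)^{1/\alpha}\le\eta^{-1}(CKQ)^{1/\alpha}s_0.$$
Now use (7) and $s_0=CQ^{q/2-3/2}\delta$. ∎

### 5.4. Following optimal matchings

**Lemma 7.** Let $U\subset\mathbb R^n$ have finitely many components, of total diameter $\ell$. Let $\mathcal T$ be a family of $Q$-tuples supported in $U$, all giving the same mass to each component. Suppose that each consecutive pair in $y_0,\dots,y_k$ is matched in some $\mathcal G_1$-optimal matching between two members of $\mathcal T$. Then $|y_0-y_k|\le6\ell$.

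*Proof.* A matching between two members of $\mathcal T$ defines a directed multigraph on the components of $U$. Every vertex has equal in-degree and out-degree. So each edge lies on a simple directed cycle, possibly a loop.

Let $X$ be the union of the components on such a cycle, and let $\ell(X)$ be their total diameter. The endpoints of the cycle's edges can be rematched within components, at cost at most $\ell(X)$. By optimality, the edges of the cycle have total length at most $\ell(X)$. Hence $\operatorname{diam}X\le2\ell(X)$.

Thus each pair $\{y_l,y_{l+1}\}$ lies in such a set $X_l$. Select a disjoint subfamily of the $X_l$ greedily, in order of decreasing $\ell(X_l)$. Each $X_l$ meets a selected $X$ with $\ell(X)\ge\ell(X_l)$, so it lies in the closed $2\ell(X)$-neighborhood of $X$.

This neighborhood has diameter at most $6\ell(X)$. The selected neighborhoods therefore have total diameter at most $6\ell$. They contain a chain from $y_0$ to $y_k$ in which consecutive sets intersect. Erasing loops from this chain proves the claim. ∎

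### 5.5. Conclusion

List the points of $g(p)$ as $y(p,1),\dots,y(p,Q)$. Put $Z=M\times[Q]$, $Z_0=A\times[Q]$ and $b(p,i)=p$. Join each pair of distinct fibers by one $\mathcal G_1$-optimal matching.

Lemmas 6 and 7 give (2) with $\Lambda=6\Lambda_0$. By Proposition 3, the map $F(p)=\sum_i\delta_{\tilde y(p,i)}$ extends $f$ and is $C\Lambda_0$-Lipschitz for $\mathcal G_\infty$.

The exponent $1/\alpha+q/2-3/2$ tends to $1/2$ as $\alpha\uparrow1$ and $q\downarrow2$. Choosing $\alpha$ and $q$ in terms of $\varepsilon$ gives $C\Lambda_0\le C_\varepsilon Q^{1/2+\varepsilon}$. ∎

## 6. The lower bounds

Configurations on a circle were used for lower bounds on retractions in [AK]. We use regular polygons on all complex lines at once.

Let $\Sigma$ be the unit sphere of $Y=\mathbb C^{d+1}$, with inner product linear in the first variable. We need a standard fact.

**Fact.** If continuous functions $c_1,\dots,c_d:\Sigma\to\mathbb C$ satisfy $c_k(\zeta v)=\zeta^{-k}c_k(v)$ whenever $|\zeta|=1$, then they have a common zero.

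Indeed, they define a section of $\bigoplus_{k=1}^dL^{\otimes k}$, where $L$ is the tautological line bundle over $\mathbb{CP}^d$. The top Chern class of this bundle is $\pm d!$ times a generator of $H^{2d}(\mathbb{CP}^d;\mathbb Z)$, so every section vanishes somewhere.

**The map.** Let $\omega=\exp(2\pi i/Q)$. For $v\in\Sigma$ put
$$\Phi(v)=\big(vv^*,\;Q^{-1}v^{\otimes Q}\big)\in H:=\mathbb C^{(d+1)\times(d+1)}\oplus Y^{\otimes Q},\qquad T(v)=\sum_{k=1}^Q\delta_{\omega^kv}.$$
We regard $H$ and $Y$ as real Hilbert spaces. We claim that
$$\min_k|v-\omega^kv'|\le(1+\pi)D,\qquad\text{where }D=|\Phi(v)-\Phi(v')|.\tag{13}$$

Multiplying $v'$ by a power of $\omega$ changes neither side. So we may write $v'=\exp(i\phi)v''$ with $\langle v,v''\rangle\ge0$ and $|\phi|\le\pi/Q$. The first coordinate of $\Phi$ gives
$$D^2\ge2(1-\langle v,v''\rangle^2)\ge|v-v''|^2.$$
Since $|v^{\otimes Q}-v''^{\otimes Q}|\le Q|v-v''|$, the second coordinate gives
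$$\tfrac2\pi|\phi|\le Q^{-1}|\exp(iQ\phi)-1|\le D+|v-v''|\le2D.$$
Thus $|v-v'|\le|v-v''|+|\phi|\le(1+\pi)D$, which is (13).

By (13), the formula $f(\Phi(v))=T(v)$ defines a map on $A=\Phi(\Sigma)$. It is $(1+\pi)Q^{1/r}$-Lipschitz for $\mathcal G_r$. Regarded as set-valued, it is $(1+\pi)$-Lipschitz for the Hausdorff metric.

Let $F$ be a Lipschitz extension of $f$, and put $P(v)=F(vv^*,0)$. Then $P$ is continuous and $P(\zeta v)=P(v)$ for $|\zeta|=1$. The point $(vv^*,0)$ is at distance $1/Q$ from $\Phi(v)$.

**The metrics $\mathcal G_r$.** Take $d=Q$ and write $P(v)=\sum\delta_{y_i}$. Let $c_k(v)$ be the $k$-th elementary symmetric function of the numbers $\langle y_i,v\rangle$. By the Fact, $c_1,\dots,c_Q$ all vanish at some $v$. For this $v$, every $y_i$ is orthogonal to $\mathbb Cv$, so $\mathcal G_r(P(v),T(v))\ge Q^{1/r}$. Hence $\operatorname{Lip}F\ge Q^{1+1/r}$, and
$$\kappa_r(Q)\ge Q/(1+\pi)>Q/5.$$

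**The Hausdorff metric.** For a nonempty subset $E$ of the unit circle with at most $Q$ points, put
$$\mu_k(E)=\int_{|z|=1}\operatorname{dist}(z,E)\,z^k\,|dz|.$$
The function $\operatorname{dist}(\cdot,E)$ is real and nonconstant, so $\mu_k(E)\neq0$ for some $k\ge1$. The space of such sets $E$ is compact, and each $\mu_k$ is continuous. So we can choose $d$ such that $\mu_1,\dots,\mu_d$ have no common zero.

Suppose that $\langle y,v\rangle\ne0$ for all $v\in\Sigma$ and all $y\in P(v)$. Then the functions
$$c_k(v)=\mu_k\big(\{\langle y,v\rangle/|\langle y,v\rangle|:y\in P(v)\}\big)$$
contradict the Fact. So some $P(v)$ contains a point orthogonal to $\mathbb Cv$. That point is at distance at least $1$ from every point of $T(v)$. Hence $\operatorname{Lip}F\ge Q$, and $\kappa_{\rm set}(Q)\ge Q/(1+\pi)>Q/5$.

This completes the proof of Theorem 1. ∎

## References

* [Ak] E. Akofor, *On Lipschitz retraction of finite subsets of normed spaces*, arXiv:1811.00603.
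* [AK] E. Akofor, L. V. Kovalev, *Growth rate of Lipschitz constants for retractions between finite subset spaces*, Studia Math. 260 (2021), 317–326.
* [Al] F. J. Almgren, *Almgren's Big Regularity Paper*, World Scientific, 2000.
* [Ba] K. Ball, *Markov chains, Riesz transforms and Lipschitz maps*, Geom. Funct. Anal. 2 (1992), 137–172.
* [BDG] P. Bouafia, T. De Pauw, J. Goblet, *Existence of $p$ harmonic multiple valued maps into a separable Hilbert space*, Ann. Inst. Fourier 65 (2015), 763–833.
* [CK] J. Cheeger, B. Kleiner, *Realization of metric spaces as inverse limits, and bilipschitz embedding in $L_1$*, Geom. Funct. Anal. 23 (2013).
* [D] N. Dym et al., *Quantitative bounds for sorting-based permutation-invariant embeddings*, arXiv:2510.22186.
* [DS] C. De Lellis, E. Spadaro, *$Q$-valued functions revisited*, Mem. Amer. Math. Soc. 211 (2011).
* [Go] J. Goblet, *Lipschitz extension of multiple Banach-valued functions in the sense of Almgren*, arXiv:math/0609606.
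* [IT] P. Indyk, N. Thaper, *Fast image retrieval via embeddings*, Workshop on Statistical and Computational Theories of Vision, 2003.
* [K1] L. V. Kovalev, *Symmetric products and finite subset spaces of absolute Lipschitz retracts*, arXiv:2610.10976.
* [K2] L. V. Kovalev, *Lipschitz clustering in normed spaces and barycentric spaces*, arXiv:2610.31555.
* [Ki] M. D. Kirszbraun, *Über die zusammenziehende und Lipschitzsche Transformationen*, Fund. Math. 22 (1934). The Hilbert space form is due to F. A. Valentine, Amer. J. Math. 67 (1945).
* [LC] W. Leeb, R. Coifman, *Hölder–Lipschitz norms and their duals on spaces with semigroups, with applications to earth mover's distance*, J. Fourier Anal. Appl. 22 (2016).
* [Le] D. Lépingle, *La variation d'ordre $p$ des semi-martingales*, Z. Wahrsch. Verw. Gebiete 36 (1976), 295–316.
* [LM] P. Logaritsch, A. Marchese, *Kirszbraun's extension theorem fails for Almgren's multiple valued functions*, arXiv:1408.2426.
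* [NPSS] A. Naor, Y. Peres, O. Schramm, S. Sheffield, *Markov chains in smooth Banach spaces and Gromov-hyperbolic metric spaces*, Duke Math. J. 134 (2006), 165–197.
* [Pi] G. Pisier, *Martingales with values in uniformly convex spaces*, Israel J. Math. 20 (1975), 326–350.
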